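\documentclass[a4paper,UKenglish]{lipics-v2019}
\usepackage{bm}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\bx}{\bm{x}}
\newcommand{\by}{\bm{y}}
\newcommand{\bz}{\bm{z}}
\newcommand{\bw}{\bm{w}}
\newcommand{\be}{\bm{e}}
\nolinenumbers

\title{Integer Linear Loops: Exact Complexity of Termination and the
  Limit of Decidability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Hosseini, Ouaknine, and Worrell showed that one can decide whether a
  single-path affine loop terminates on all integer initial values.  We
  determine the complexity of this problem: it is
  \(\Pi_2^p\)-complete, and it is solvable in polynomial time when the
  number of variables is fixed.  Over the rationals it is solvable in
  polynomial time in all dimensions.  We then consider the open
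  question of whether decidability over the integers extends to
  single-path linear-constraint loops, in which the update is given by
  linear inequalities.  We show that it does not.  Termination of such
  loops is undecidable, and indeed \(\Pi_2^0\)-complete for finitely
  branching loops, even if the number of variables is fixed and no
  state has more than two successors.
\end{abstract}

\section{Introduction}
Whether a loop halts on every input is one of the first questions that
a program verifier must answer.  We study it for \emph{single-path
  affine loops}
\begin{gather}
  \mathit{while}\;(B\bx>\bm b)\;\mathit{do}\;\bx:=A\bx+\bm a
  \label{eq:affine}
\end{gather}
and for their nondeterministic extension, \emph{linear-constraint
  loops}, which may step from \(\bx\) to any \(\bx'\) such that
\begin{gather}
  B\bx+B'\bx'\geq\bm b\,.
  \label{eq:slc}
\end{gather}
Unless stated otherwise, the coefficients are integers and the state
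ranges over \(\ZZ^d\).  A loop \emph{terminates} if it has no infinite
run, from any initial state.

Termination of affine loops was proved decidable over \(\RR\) by
Tiwari~\cite{T04} and over \(\QQ\) by Braverman~\cite{B06}.  Over
\(\ZZ\), Ouaknine, Sousa Pinto, and Worrell~\cite{OPW15} gave an
exponential-space procedure for diagonalisable \(A\), and Hosseini,
Ouaknine, and Worrell~\cite{HOW19} proved decidability for all \(A\).
The latter paper states no complexity bound.  Its procedure passes to an
exponentially large power of the update and then searches for integer
points in exponentially many convex semi-algebraic sets.  Tight bounds
are known for special cases: Hark, Frohn, and Giesl~\cite{HFG25} proved
coNP-completeness when \(A\) has rational spectrum, allowing also
disjunctions in the guard.

Our first result (Theorem~\ref{thm:affine}) is that termination of
affine loops over \(\ZZ\) is \(\Pi_2^p\)-complete.  The difficulty comes
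only from those eigenvalues of \(A\) that are roots of unity.  If their
number is bounded, and in particular in fixed dimension, the problem is
solvable in polynomial time.  We also show that a non-terminating loop
always has a non-terminating initial value of polynomial bit size, and
that termination over \(\QQ\) is decidable in polynomial time
(Corollary~\ref{cor:Q}).

The natural next step would be to extend the theorem of~\cite{HOW19} to
the loops~\eqref{eq:slc}.  The question goes back to
Braverman~\cite{B06}, who asked how much nondeterminism can be added
before termination becomes undecidable; see the survey~\cite{BGOW25}.
Over \(\RR\), decidability was shown in dimension two by Guilmant et
al.~\cite{GLOW24}, and recently in all dimensions by Karimov, Ouaknine,
and Worrell~\cite{KOW26}.  Over \(\ZZ\) the question has remained open.
Ben-Amram, Genaim, and Masud~\cite{BGM12} simulated Petri nets by such
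loops and obtained undecidability when an irrational coefficient is
permitted.  Carelli~\cite{C26} related the one-variable case to
generalised Collatz sequences.

Our second result (Theorem~\ref{thm:slc}) is that termination of
linear-constraint loops over \(\ZZ\) is undecidable.  A fixed number of
variables and a binary choice at each step suffice, and we identify the
degree of unsolvability for finitely branching loops.  It follows that
no effective proof method, such as the synthesis of ranking
functions~\cite{PR04}, can be complete for integer linear-constraint
loops.  We do not settle the case of linear-constraint loops over
\(\QQ\), nor the exact degree when infinite branching is allowed.

For the upper bounds we discard, in polynomial time, every guard that
can be satisfied by exponential growth.  What remains is a single
integer linear program with exponentially many short constraints.  The
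role of positive eigenvalues and the descent through rational subspaces
come from~\cite{T04,B06}.  Adding a fast-growing run to create slack,
and describing polynomial runs by their finite differences, are devices
also used over the reals in~\cite{KOW26}; see also~\cite{LH18}.  The
\(\Pi_2^p\) lower bound uses the encoding of truth assignments by
residues modulo primes from~\cite{SM73,BP02}.

The undecidability proof faces two obstacles: a convex relation cannot
express a conditional zero test, and there is no initial condition.  For
the first we use the fact that a vehicle which can only just stop before
a wall must brake fully until it gets there.  This forces a control
phase to last for a prescribed time.  The construction was suggested by
the extremal property of Euler splines in Landau's problem~\cite{Sch73}.
For the second we bound a long-run average, which forces every infinite
run to visit a known configuration.  Long-run averages of counters were
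studied for vector addition systems in~\cite{CHO20}.  As
in~\cite{BGM12}, finite control is encoded by \(0/1\) variables.

\section{Background}
Numbers are written in binary and \(\|\cdot\|\) is the maximum norm.  A
quantity is \emph{moderate} if its absolute value is at most
\(2^{p(s)}\), where \(s\) is the size of the input and \(p\) is a
polynomial that does not depend on the input.

\subsection{Matrix Powers and Algebraic Numbers}
Let \(M\in\QQ^{n\times n}\) and \(V:=M^n\QQ^n\).  For a non-zero
eigenvalue \(\lambda\), let \(\pi_\lambda\) be the spectral projection
onto its generalised eigenspace and put
\(N_\lambda:=(\lambda^{-1}M-I)\pi_\lambda\).  These matrices are
polynomials in \(M\) over \(\QQ(\lambda)\), and replacing \(\lambda\) by
a Galois conjugate conjugates them accordingly.  On \(V\) we have, for
all \(k\geq0\),
\begin{gather}
  M^k=\sum_{\lambda\neq0}\;\sum_{j<n}\binom kj\lambda^k
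  N_\lambda^j\pi_\lambda\,.
  \label{eq:power}
\end{gather}

We use the following standard facts~\cite{LLL82,Coh93}.  In polynomial
time one can factor the characteristic polynomial, approximate the
eigenvalues, compare their moduli, recognise those that are positive or
are roots of unity, and do linear algebra over \(\QQ(\lambda)\) for any
single eigenvalue \(\lambda\).  By Liouville's inequality, a non-zero
algebraic number of polynomially bounded degree and logarithmic height
is moderate, and so is its inverse.  This applies to the non-zero minors
of polynomial-size matrices over \(\QQ(\lambda)\), and to
\(1-|\lambda|/|\lambda'|\) for eigenvalues with
\(|\lambda|<|\lambda'|\).  We also need Kronecker's theorem: a non-zero
algebraic integer that is not a root of unity has a conjugate of modulus
greater than \(1\).

\subsection{Linear and Integer Programming}
Rational linear programs and systems of linear Diophantine equations can
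be solved, and lattice bases computed, in polynomial time~\cite{Sch86}.
Gordan's theorem says that if finitely many linear forms on a real
vector space are nowhere simultaneously positive, then a non-trivial
non-negative combination of them is zero.

\begin{theorem}[{\cite[Section 17.1]{Sch86}, \cite{Kan87}}]
  \label{thm:ILP}
  Consider a system of rational linear inequalities in \(n\) variables,
  each of size at most \(\varphi\).  If it has an integer solution, then
  it has one of size polynomial in \(n\) and \(\varphi\), whatever the
  number of inequalities.  Integer solvability can be decided in time
  \(n^{O(n)}\) times a polynomial in the size of the system.
\end{theorem}

\subsection{Counter Machines}
A \emph{multiplicative machine} has a finite set \(Q\) of states, some
of which are \emph{marked}, a marked initial state \(q_0\), and maps
\[
  \delta:Q\times\ZZ/6\ZZ\to Q\,,\qquad
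  \mu:Q\times\ZZ/6\ZZ\to\{\tfrac53,\tfrac52,5,10,15\}\,,
\]
such that \(\mu(q,k)k\in\ZZ\) for all \(q\in Q\) and \(k\in\ZZ\).  Its
computation on an integer input \(k_0\geq2\) is the infinite sequence
given by \(q_{i+1}=\delta(q_i,k_i)\) and \(k_{i+1}=\mu(q_i,k_i)k_i\).

\begin{proposition}
  \label{prop:machine}
  There is a multiplicative machine for which it is \(\Pi^0_2\)-hard to
  decide, given \(k_0\), whether \(q_i\) is marked for infinitely many
  \(i\).
\end{proposition}
\begin{proof}
  The set of indices of infinite recursively enumerable sets is
  \(\Pi^0_2\)-complete~\cite{Soa87}.  By Minsky's
  simulation~\cite[Chapter 14]{Min67} there is a two-counter machine
  that never halts and that, started on a computable encoding of an
  index, executes a marked instruction once for each element of the
  corresponding set.  Prefix a marked instruction that is executed just
  once.  Represent counter values \(a,b\) by \(k=2^a3^b5^j\), where
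  \(j\geq1\) is incremented at every step.  The residue of \(k\) modulo
  \(6\) determines the outcome of both zero tests.
\end{proof}

\section{Spectral Analysis of the Guards}
\label{sec:spectral}
In this section the input is a matrix \(M\in\QQ^{n\times n}\) and
rational linear forms \(g_1,\ldots,g_m\), called guards.  We study the
set
\[
  \mathcal N:=\{\by\in V: g_i(M^k\by)\geq0\text{ for all \(i\) and all }
  k\geq0\}\,.
\]
Put \(h_{i,\lambda,j}:=g_iN_\lambda^j\pi_\lambda\).
By~\eqref{eq:power}, for \(\by\) in the real span of \(V\),
\begin{gather}
  g_i(M^k\by)=\sum_{\lambda\neq0}\;\sum_{j<n}\binom kj\lambda^k\,
  h_{i,\lambda,j}(\by)\,.
  \label{eq:closed}
\end{gather}

By a \emph{subspace} we mean an \(M\)-invariant \(\QQ\)-subspace
\(U\subseteq V\), given by a basis of polynomial size.  We write
\(U_\RR\) for its real span.  Guard \(i\) is \emph{active} on \(U\) if
\(g_i\) does not vanish on \(U\).  In that case let \((\rho_i,j_i)\) be
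the lexicographically greatest pair \((|\lambda|,j)\) such that
\(h_{i,\lambda,j}\) does not vanish on \(U\).  Define the real form
\(\ell_i:=h_{i,\rho_i,j_i}\), with \(\ell_i:=0\) if \(\rho_i\) is not an
eigenvalue.  These data depend on \(U\).  We call \(U\) \emph{positive}
if some \(\by\in U_\RR\) has \(\ell_i(\by)>0\) for all active \(i\).

\subsection{Descent to a Positive Subspace}
The first lemma is a form of the classical fact that a non-negative
linear recurrence sequence, if not eventually zero, has a positive
dominant root.

\begin{lemma}
  \label{lem:dominant}
  Let \(i\) be active on \(U\) and let \(\by\in\mathcal N\cap U\).  Then
  \(|h_{i,\lambda,j_i}(\by)|\leq\ell_i(\by)\) for every eigenvalue
  \(\lambda\) of modulus \(\rho_i\).
\end{lemma}
\begin{proof}
  By~\eqref{eq:closed}, for \(k\geq n\) we have
  \[
    0\leq u_k:=\frac{g_i(M^k\by)}{\binom k{j_i}\rho_i^k}
    =\sum_{|\lambda|=\rho_i}h_{i,\lambda,j_i}(\by)(\lambda/\rho_i)^k
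    +o(1)\,.
  \]
  The Ces\`aro means of \(u_k(\lambda/\rho_i)^{-k}\) converge to
  \(h_{i,\lambda,j_i}(\by)\), and those of \(u_k\) converge to
  \(\ell_i(\by)\).  Now apply the triangle inequality.
\end{proof}

\begin{lemma}
  \label{lem:LP}
  Given a subspace \(U\) and a set \(S\) of active guards, we can decide
  in polynomial time whether the system \(\ell_i(\by)>0\) (\(i\in S\))
  has a solution in \(U_\RR\).  If it does, then some
  \(\by_*\in U_\RR\) of moderate norm has \(\ell_i(\by_*)\geq1\) for all
  \(i\in S\).
\end{lemma}
\begin{proof}
  Suppose the system is solvable.  Then every \(\rho_i\) with \(i\in S\)
  is an eigenvalue.  For each such value \(\rho\), the polyhedron
  \(\{\by\in U_\RR:\ell_i(\by)\geq1\text{ for all \(i\in S\) with }
  \rho_i=\rho\}\) is non-empty and defined over \(\QQ(\rho)\).  By
  Cramer's rule it contains a point \(\by_\rho\) of moderate norm.  Now
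  \(\pi_\rho\) preserves \(U_\RR\), and \(\ell_i\pi_\rho\) equals
  \(\ell_i\) if \(\rho=\rho_i\) and \(0\) otherwise.  So we may take
  \(\by_*:=\sum_\rho\pi_\rho\by_\rho\).

  Let \(R=2^{p(s)}\) be the resulting a priori bound on \(\|\by_*\|\).
  Compute rational forms \(\tilde\ell_i\) that differ from \(\ell_i\) by
  at most \(1/4\) on the ball of radius \(R\).  The system is solvable
  if and only if the rational linear program \(\by\in U_\RR\),
  \(\|\by\|\leq R\), \(\tilde\ell_i(\by)\geq1/2\) (\(i\in S\)) is
  feasible.
\end{proof}

\begin{proposition}
  \label{prop:descent}
  A positive subspace containing \(\mathcal N\) can be computed in
  polynomial time.
\end{proposition}
\begin{proof}
  Start with \(U=V\).  Suppose that \(U\supseteq\mathcal N\) is not
  positive.  By deleting guards one at a time and using
  Lemma~\ref{lem:LP}, find an inclusion-minimal set \(S\) of active
  guards for which the system is unsolvable.  By Gordan's theorem and
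  minimality, a combination of the \(\ell_i\) (\(i\in S\)) with strictly
  positive coefficients vanishes on \(U\).  By
  Lemma~\ref{lem:dominant} each \(\ell_i\) is non-negative on
  \(\mathcal N\), so each \(\ell_i\) with \(i\in S\) vanishes on
  \(\mathcal N\).

  Pick \(i\in S\) and \(\lambda\) of modulus \(\rho_i\) such that
  \(h:=h_{i,\lambda,j_i}\) does not vanish on \(U\).  By
  Lemma~\ref{lem:dominant} again, \(h\) vanishes on \(\mathcal N\).
  Thus \(U':=\{\by\in U:h(\by)=0\}\) contains \(\mathcal N\) and has
  smaller dimension than \(U\).  It is \(M\)-invariant, since
  \(hM=\lambda(h+h_{i,\lambda,j_i+1})\) and \(h_{i,\lambda,j_i+1}\)
  vanishes on \(U\).  Replace \(U\) by \(U'\) and repeat.

  There are at most \(n\) iterations.  Expanding \(h\) in the power
  basis of \(\QQ(\lambda)\) turns \(h(\by)=0\) into at most \(n\)
  rational equations, which have polynomial size and do not depend on
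  \(U\).  Every subspace that arises is cut out of \(V\) by such
  equations, and hence has a basis of polynomial size.
\end{proof}

\subsection{A Dominating Integer Point}
In a positive subspace a single orbit dominates all others, at every
time step and not only asymptotically.

\begin{proposition}
  \label{prop:unit}
  Let \(U\) be a positive subspace, \(S\) a set of active guards, and
  \(U'\subseteq U\) a subspace with
  \(\pi_{\rho_i}U_\RR\subseteq U'_\RR\) for all \(i\in S\).  There is
  \(\be\in U'\cap\ZZ^n\) of moderate norm such that, for all
  \(i\in S\), \(k\geq0\), and \(\by\in U_\RR\),
  \[
    g_i(M^k\be)>0\qquad\text{and}\qquad
    |g_i(M^k\by)|\leq\|\by\|\,g_i(M^k\be)\,.
  \]
\end{proposition}
\begin{proof}
  Put \(\phi_i(k):=\rho_i^k\sum_{j\leq j_i}\binom kj>0\).  For
  \(0<\theta<1\) and \(j<n\) we have
  \(\binom kj\theta^k\leq\sum_{l}\binom lj\theta^l\leq(1-\theta)^{-n}\).
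  Applying this with \(\theta=|\lambda|/\rho_i\) to the terms
  of~\eqref{eq:closed} with \(|\lambda|<\rho_i\), we obtain a moderate
  \(C\geq1\) such that
  \begin{gather}
    |g_i(M^k\by)|\leq C\|\by\|\phi_i(k)\qquad
    (i\in S,\ k\geq0,\ \by\in U_\RR)\,.
    \label{eq:upper}
  \end{gather}

  Take \(\by_*\) from Lemma~\ref{lem:LP}, and let
  \(\sigma_1<\sigma_2<\cdots\) be the distinct values of \(\rho_i\) for
  \(i\in S\).  For a parameter \(K\) define
  \[
    \bw_r:=\sum_{j<n}K^jN_{\sigma_r}^j\pi_{\sigma_r}\by_*\in U'_\RR\,.
  \]
  Suppose that \(\rho_i=\sigma_r\) and \(j\leq j_i\).  Then
  \(h_{i,\sigma_r,j}(\bw_r)=\sum_lK^lh_{i,\sigma_r,j+l}(\by_*)\) is a
  polynomial in \(K\) with moderate coefficients and leading coefficient
  \(\ell_i(\by_*)\geq1\).  Fix a moderate \(K\) for which all these
  values are at least \(1\).  By~\eqref{eq:closed},
  \[
    g_i(M^k\bw_r)\geq\phi_i(k)\ \text{ if }\sigma_r=\rho_i\,,\qquad
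    g_i(M^k\bw_r)=0\ \text{ if }\sigma_r>\rho_i\,.
  \]

  Let \(W:=\sum_r\|\bw_r\|\).  Rounding coordinates in a basis of \(U'\)
  consisting of integer vectors shows that every point of \(U'_\RR\) is
  within a moderate distance \(E\) of \(U'\cap\ZZ^n\).  Put
  \(F:=C(W+E+1)\) and choose \(\be\in U'\cap\ZZ^n\) within distance
  \(E\) of \(\sum_rF^r\bw_r\).  Its norm is moderate.  If
  \(\rho_i=\sigma_r\) then~\eqref{eq:upper} gives
  \[
    g_i(M^k\be)\geq\bigl(F^r-CWF^{r-1}-CE\bigr)\phi_i(k)
    \geq C\phi_i(k)\,.
  \]
  Together with~\eqref{eq:upper}, this proves the proposition.
\end{proof}

To apply this to the loop~\eqref{eq:affine} we take \(n=d+1\) and
\(M=\bigl(\begin{smallmatrix}A&\bm a\\0&1\end{smallmatrix}\bigr)\).  We
write \(t\) for the last coordinate form, so that \(tM=t\).  Affine
functions of \(\bx\) become linear forms in \((\bx,t)\).

\begin{corollary}
  \label{cor:Q}
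  Termination over \(\QQ^d\) of affine loops, with rational coefficients
  and with strict and non-strict guard inequalities, is decidable in
  polynomial time.
\end{corollary}
\begin{proof}
  Add the strict guard \(t>0\) and compute \(U\) by
  Proposition~\ref{prop:descent}.  If \(\bx\) is non-terminating then
  \(M^n(\bx,1)\in\mathcal N\subseteq U\), so all strict guards are
  active on \(U\).  Conversely, suppose that they are all active.  Apply
  Proposition~\ref{prop:unit} with \(U'=U\) and \(S\) the set of all
  active guards.  Along the orbit of \(\be/t(\be)\) the active guards
  are positive and the others are zero, so this point is
  non-terminating.
\end{proof}

\section{Integer Non-Terminating Points}
\label{sec:integer}
We return to the loop~\eqref{eq:affine} over \(\ZZ^d\).  As \(u>0\) is
equivalent to \(u-1\geq0\) for an integer \(u\), the non-terminating
initial values correspond to the points \(\by\in\ZZ^n\) with
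\(t(\by)=1\) and \(g_i(M^k\by)\geq0\) for all \(i\) and \(k\), where the
\(g_i\) are integer linear forms.  Let \(d_0\) be the number of
eigenvalues of \(A\), with multiplicity, that are roots of unity.

\subsection{Discarding Exponential Growth}
Let \(U\) be given by Proposition~\ref{prop:descent}.  Write
\(U=U_c\oplus U_e\), where the eigenvalues of \(M\) on \(U_c\) are roots
of unity and those on \(U_e\) are not.  Both summands are rational and
computable in polynomial time.  Let \(\pi:U\to U_c\) be the projection
along \(U_e\), and define
\[
  \Gamma:=\pi(U\cap\ZZ^n)\,,\qquad
  J:=\{i:g_i\text{ vanishes on }U_e\}\,.
\]
Then \(\Gamma\) is a lattice of rank \(n_0:=\dim U_c\leq d_0+1\), and
\(M\Gamma\subseteq\Gamma\).  The form \(t\) vanishes on \(U_e\), because
\(t(M-I)=0\) and \(M-I\) is invertible on \(U_e\).

\begin{proposition}
  \label{prop:reduce}
  The loop is non-terminating if and only if there is \(\bz\in\Gamma\)
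  such that
  \begin{gather}
    t(\bz)=1\quad\text{and}\quad g_i(M^k\bz)\geq0\quad
    (i\in J,\ k\geq0)\,.
    \label{eq:reduced}
  \end{gather}
  If \(\bz\) has moderate norm, then so has some non-terminating initial
  value.
\end{proposition}
\begin{proof}
  If \(\by\) is non-terminating then
  \(M^n\by\in\mathcal N\cap\ZZ^n\subseteq U\), and \(\bz:=\pi(M^n\by)\)
  satisfies~\eqref{eq:reduced}.

  For the converse, consider \(i\notin J\).  Some \(h_{i,\lambda,j}\),
  with \(\lambda\) not a root of unity, does not vanish on \(U\).  Since
  \(U\) is rational, the same holds for every conjugate of \(\lambda\).
  Kronecker's theorem gives \(\rho_i>1\), so
  \(\pi_{\rho_i}U_\RR\subseteq(U_e)_\RR\).  We may therefore apply
  Proposition~\ref{prop:unit} with \(U'=U_e\) and \(S\) the complement
  of \(J\), obtaining \(\be\in U_e\cap\ZZ^n\).

  Given \(\bz\), choose \(\by\in U\cap\ZZ^n\) with \(\pi(\by)=\bz\) and
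  put \(\by':=\by+\|\by\|\be\in\ZZ^n\).  Then \(t(\by')=1\).  For
  \(i\in J\) we have \(g_i(M^k\by')=g_i(M^k\bz)\geq0\), and for
  \(i\notin J\) we have \(g_i(M^k\by')\geq0\) by the choice of \(\be\).
  So \(\by'\) is non-terminating.  Finally, \(\by\) is a solution of a
  system of linear Diophantine equations, and can be taken to have
  moderate norm if \(\bz\) has.
\end{proof}

\subsection{Roots of Unity}
Let \(L\) be the least common multiple of the orders of those
eigenvalues of \(M\) that are roots of unity.  A root of unity of degree
\(r\) has order at most \(2r^2\), so \(L\leq(d_0+2)^{O(d_0)}\).  Consider
the following integer program in the unknown \(\bz\in\Gamma\):
\begin{gather}
  t(\bz)=1\,,\qquad g_i\bigl(M^r(M^L-I)^j\bz\bigr)\geq0\quad
  (i\in J,\ 0\leq r<L,\ 0\leq j<n_0)\,.
  \label{eq:ILP}
\end{gather}

\begin{proposition}
  \label{prop:ILP}
  Every solution of~\eqref{eq:ILP} satisfies~\eqref{eq:reduced}, and
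  if~\eqref{eq:reduced} has a solution in \(\Gamma\) then so
  does~\eqref{eq:ILP}.  In coordinates with respect to a basis of
  \(\Gamma\), each constraint in~\eqref{eq:ILP} can be computed from
  \((i,r,j)\) in polynomial time.
\end{proposition}
\begin{proof}
  Since \((M^L-I)^{n_0}=0\) on \(U_c\), for \(q\in\NN\) we have
  \[
    P_{i,r}(q):=g_i(M^{r+qL}\bz)
    =\sum_{j<n_0}\binom qj g_i\bigl(M^r(M^L-I)^j\bz\bigr)\,.
  \]
  This gives the first claim.  If \(\bz\) satisfies~\eqref{eq:reduced},
  then each polynomial \(P_{i,r}\) is zero or has positive leading
  coefficient.  The same then holds for its iterated forward
  differences, so these are all non-negative at a sufficiently large
  \(q\).  The \(j\)-th difference at \(q\) equals
  \(g_i(M^r(M^L-I)^jM^{qL}\bz)\).  Hence \(M^{qL}\bz\)
  solves~\eqref{eq:ILP}.

  By~\eqref{eq:power}, the integer matrix of \(M^k\) on \(\Gamma\) has
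  entries bounded by a moderate multiple of \((k+1)^n\).  For
  \(k\leq L\) it can thus be computed in polynomial time by repeated
  squaring.
\end{proof}

The number of constraints in~\eqref{eq:ILP} can be exponential.  The
next proposition shows that this reflects a real difficulty.

\begin{proposition}
  \label{prop:hard}
  Termination of affine loops over \(\ZZ\) is \(\Pi_2^p\)-hard, even if
  \(A\) is a permutation matrix and \(\bm a=\bm 0\).
\end{proposition}
\begin{proof}
  Deciding the truth of \(\exists X\,\forall Y\,\psi(X,Y)\), with
  \(\psi\) in 3-DNF, is \(\Sigma_2^p\)-complete~\cite{Sto76}.  We build
  a loop that is non-terminating just when this sentence is true.  Let
  \(p_j\) be the \(j\)-th prime.  For a term \(T\) of \(\psi\), let
  \(P_T\) be the product of those \(p_j\) for which \(Y_j\) occurs in
  \(T\).  Call \(r\in\ZZ/P_T\ZZ\) \emph{good} for \(T\) if the
  assignment ``\(Y_j\) is true iff \(p_j\mid r\)'' satisfies the
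  universal literals of \(T\).

  The loop has a variable \(x_l\) for each \(X_l\), variables \(s_j[r]\)
  for \(r\in\ZZ/p_j\ZZ\), and variables \(w_T[r]\) for
  \(r\in\ZZ/P_T\ZZ\).  There are polynomially many of these.  The update
  fixes \(x_l\) and rotates the arrays: \(s_j[r]:=s_j[r-1]\) and
  \(w_T[r]:=w_T[r-1]\).  The guard requires that:
  \begin{itemize}
  \item all variables lie in \([0,1]\), and \(\sum_rs_j[r]=1\) for each
    \(j\);
  \item \(w_T[r]\leq s_j[r\bmod p_j]\) whenever \(Y_j\) occurs in \(T\);
  \item \(w_T[r]\leq x_l\) for each literal \(X_l\) of \(T\), and
    \(w_T[r]\leq1-x_l\) for each literal \(\neg X_l\);
  \item \(\sum_T\sum_{r\text{ good for }T}w_T[r]\geq1\).
  \end{itemize}
  A state satisfying the guard defines the assignment \(X_l=x_l\),
  \(Y_j=s_j[0]\).  In such a state \(w_T[r]=1\) for some \(T\) and some
  good \(r\), and this forces \(T\) to be true.  Along an infinite run
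  \(X\) is constant while, by the Chinese Remainder Theorem, \(Y\) takes
  every value.  So the sentence is true.

  Conversely, let \(x\) witness the sentence.  Set \(s_j[0]=1\) for all
  \(j\), set \(w_T[0]=1\) for the terms whose existential literals are
  true under \(x\), and set all other array entries to \(0\).  After
  \(k\) steps the non-zero entries have index \(k\), and
  \(k\bmod P_T\) is good for at least one of these terms.  So the guard
  holds forever.
\end{proof}

We can now assemble the decision procedure for the
loop~\eqref{eq:affine}.
\begin{enumerate}
\item Compute a positive subspace \(U\supseteq\mathcal N\).
\item Compute \(J\), \(L\), and a basis of \(\Gamma\).
\item Report non-termination exactly when~\eqref{eq:ILP} is solvable.
\end{enumerate}
It is correct by Propositions~\ref{prop:reduce} and~\ref{prop:ILP}, and
Steps 1 and 2 take polynomial time.  By Theorem~\ref{thm:ILP},
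if~\eqref{eq:ILP} is solvable then it has a solution of polynomial size.
We may guess this solution and check the constraint \((i,r,j)\) under a
universal quantifier, which puts non-termination in \(\Sigma_2^p\).
Alternatively we may write out all of the at most \(mLn_0+1\)
constraints and use the algorithm of Theorem~\ref{thm:ILP}.  If
\(L\leq2\) the program has polynomial size and non-termination is in NP.
It is NP-hard already for the identity update, where it is integer
programming.  With Proposition~\ref{prop:hard} we obtain our first main
result.

\begin{theorem}
  \label{thm:affine}
  Termination of single-path affine loops over the integers is
  \(\Pi_2^p\)-complete.  Moreover:
  \begin{enumerate}
  \item every non-terminating loop has a non-terminating initial value
    of polynomial bit size;
  \item on inputs of size \(s\) the problem is decidable in time
    \((d_0+2)^{O(d_0)}s^{O(1)}\), and hence in polynomial time in fixed
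    dimension;
  \item the problem is coNP-complete for loops in which no root of unity
    other than \(\pm1\) is an eigenvalue of \(A\).
  \end{enumerate}
\end{theorem}

\section{Linear-Constraint Loops}
\label{sec:slc}
Fix the machine of Proposition~\ref{prop:machine} and an input \(k_0\),
with computation \((q_i,k_i)_{i\geq0}\).  We construct a
loop~\eqref{eq:slc} that terminates if and only if infinitely many
\(q_i\) are marked.  The number \(k_i\) will be represented by the
length of time for which the loop stays in one phase of its control.

\subsection{Brakes}
A \emph{brake} is a triple of registers \((y,v,z)\), updated by
\[
  y'=y+v\,,\qquad v'=v+a\,,\qquad z'=z+b\,,
\]
where the \emph{rates} \((a,b)\) may change from step to step.  We call
\(a\) the \emph{acceleration}.

\begin{lemma}
  \label{lem:load}
  Let \(r_1,r_2,r_3\) be positive integers with \(r_3<r_1\), and put
  \[
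    \alpha:=\frac{r_3(r_2+r_3)}{r_1(r_1+r_2)}<1\,,\qquad
    \beta:=\frac{\alpha r_1+r_3}{r_2}\,.
  \]
  Starting from \((0,0,0)\), apply the rates \((\alpha,0)\) for \(r_1\)
  steps, then \((-\beta,r_3/r_2)\) for \(r_2\) steps, and then
  \((1,-1)\) for \(r_3\) steps.  Then \(y,z\geq0\) throughout, the third
  stage begins in the state \((r_3(r_3+1)/2,-r_3,r_3)\), and it ends in
  \((0,0,0)\).  The rates depend only on the ratios \(r_1:r_2:r_3\).
\end{lemma}
\begin{proof}
  The claims about \(z\) and about the ratios are immediate.  Let
  \(a_0,\ldots,a_{T-1}\) be the accelerations.  The final value of \(v\)
  is \(\sum_ta_t=\alpha r_1-\beta r_2+r_3=0\).  Hence the final value of
  \(y\) is \(\sum_t(T-1-t)a_t=-\sum_t(t-t_0)a_t\) for any \(t_0\).
  Taking for \(t_0\) the mean index of the second stage, this equals
  \[
    \tfrac12\alpha r_1(r_1+r_2)-\tfrac12r_3(r_2+r_3)=0\,.
  \]
  Running the third stage backwards gives its initial state.  Finally,
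  \(v\) rises from \(0\), falls, and rises back to \(0\), so it is first
  non-negative and then non-positive.  Thus \(y\) rises from \(0\) and
  then falls to \(0\).
\end{proof}

\begin{lemma}
  \label{lem:brake}
  Suppose that a brake starts with \(y=r(r+1)/2\) and \(v=-r\), where
  \(r\) is a positive integer, and that its accelerations
  \(a_0,a_1,\ldots\) are at most \(1\).  If \(y\geq0\) after \(r+1\)
  steps, then \(a_0=\cdots=a_{r-1}=1\).
\end{lemma}
\begin{proof}
  After \(r+1\) steps,
  \(y=\frac{r(r+1)}2-(r+1)r+\sum_{t<r}(r-t)a_t
  =-\sum_{t<r}(r-t)(1-a_t)\).
\end{proof}

\subsection{Simulating the Machine}
\label{sec:simulation}
\subparagraph*{Modes.}
The control of the loop is a finite directed graph of \emph{modes}.  A
\emph{block}, which simulates one step of the machine, consists of
eighteen \emph{phases} numbered \(0,\ldots,17\).  There are two
\emph{idle} modes, \(\mathsf{drain}\) and \(\mathsf{wait}\).  The other
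modes are \emph{working} modes, of the form \((\nu,q)\) or
\((\nu,q,f,s,\varepsilon)\), where:
\begin{itemize}
\item \(\nu\) is the multiplier used by the previous step of the
  machine, or \(\bot\) in a first block;
\item \(q\in Q\) is the state of the machine;
\item \(f\) is the phase, with the \emph{entry mode} \((\nu,q)\)
  belonging to phase \(0\);
\item \(s\in\ZZ/6\ZZ\) counts the steps of phase \(0\);
\item \(\varepsilon\in\{0,1\}\) equals \(1\) if the block is to be the
  last.
\end{itemize}
Every mode has exactly two successors:
\begin{align*}
  (\nu,q)&\to(\nu,q,0,2,0),\ (\nu,q,0,2,1)\\
  (\nu,q,0,s,\varepsilon)&\to(\nu,q,0,s+1,\varepsilon),\
    (\nu,q,1,s,\varepsilon)\\
  (\nu,q,f,s,\varepsilon)&\to\text{itself},\ (\nu,q,f+1,s,\varepsilon)
    &&(1\leq f\leq16)\\
  (\nu,q,17,s,0)&\to\text{itself},\ (\mu(q,s),\delta(q,s))\\
  (\nu,q,17,s,1)&\to\text{itself},\ \mathsf{drain}\\
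  \mathsf{drain}&\to\text{itself},\ \mathsf{wait}\\
  \mathsf{wait}&\to\text{itself},\ \mathsf{start}:=(\bot,q_0)\,.
\end{align*}
For each mode \(m\) the loop has a variable \(u_m\), subject to
\[
  u_m,u'_m\geq0\,,\qquad\sum_mu_m=\sum_mu'_m=1\,,\qquad
  u_m\leq\sum_{m\to m'}u'_{m'}\,.
\]
Over the integers, this says that each state has one current mode and
that the modes follow the graph.  Any function of the current mode is a
linear form in the \(u_m\).  Each remaining variable will be updated by
an affine function of the current state, so every state has at most two
successors.

\subparagraph*{The timer.}
A register \(\tau\) controls the phases of a first block.  In modes with
\(\nu=\bot\) it increases by \(1\) in even phases and decreases by \(1\)
in odd phases.  In all other modes it is unchanged.  We require
\(0\leq\tau\leq k_0\).  For each edge \(m\to m'\) that ends a phase
\(f\) of a block with \(\nu=\bot\), we also require
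\[
  \tau'\geq k_0(u_m+u'_{m'}-1)\ \text{ if \(f\) is even,}\qquad
  \tau'\leq k_0(2-u_m-u'_{m'})\ \text{ if \(f\) is odd.}
\]
These constraints force \(\tau'=k_0\), respectively \(\tau'=0\), when
the edge is taken, and add nothing otherwise.  This is the only place
where \(k_0\) enters the construction.

\subparagraph*{The brakes.}
For \(g=0,\ldots,17\) a brake \((y_g,v_g,z_g)\) controls phase \(g\) of
the later blocks.  A \emph{cycle} of brake \(g\) consists of phases
\(g+1,\ldots,17\) of one block followed by phases \(0,\ldots,g\) of the
next.  Suppose that the phases of these two blocks have lengths \(k\)
and \(\mu k\) respectively, where \(\mu\) is one of the five
multipliers.  Let \(r_1\) be the total length of the first sixteen
phases of the cycle, and let \(r_2,r_3\) be the lengths of the last two.
Then \(r_3\leq15k<16k\leq r_1\), and the ratios \(r_1:r_2:r_3\) depend
only on \(g\) and \(\mu\).  So Lemma~\ref{lem:load} prescribes rates for
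each phase of the cycle, which depend only on the phase, on \(g\), and
on \(\mu\).

In a working mode of phase \(f\), brake \(g\) receives the rates
prescribed for phase \(f\) with multiplier \(\nu\) if \(f\leq g\), and
with multiplier \(\mu(q,s)\) if \(f>g\).  As exceptions, its rates are
zero if \(f\leq g\) and \(\nu=\bot\), if \(f>g\) and \(\varepsilon=1\),
and in idle modes.  Observe that:
\begin{quote}
  \((*)\) the acceleration of brake \(g\) is at most \(1\) in every
  mode, and equals \(1\) only in modes of phase \(g\).
\end{quote}

We add two further brakes, for use in Section~\ref{sec:monitors}.  Brake
\(18\) has accelerations \(1,-2,1\) in phases \(0,1,2\), and brake
\(19\) has accelerations \(1,-2,1\) in phases \(1,2,3\).  All their
other rates are zero.  For all twenty brakes we require
\[
  y_g\geq0\,,\qquad y_g+v_g\geq0\,,\qquad z_g\geq0\,.
\]
Let \(D\) be a common denominator of the rates.  The brake registers
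range over \(D^{-1}\ZZ\); formally, the loop stores \(D\) times their
values.

\subparagraph*{Rounds.}
A state is \emph{at rest} if \(\tau\) and all brake registers are zero.
A \emph{round} is a part of a run that begins in \(\mathsf{start}\) and
lasts until the next idle mode, or forever if there is none.  Its blocks
are numbered from \(0\).  A round is \emph{faithful} if it begins at
rest and each phase of each block \(i\) has length \(k_i\).  In that
case, by induction, the modes of block \(i\) carry the state \(q_i\),
the multiplier \(\nu=k_i/k_{i-1}\) if \(i\geq1\), and, from phase \(1\)
on, the residue \(s=k_i\bmod6\).

Consider a block whose phases all have length \(k\), and suppose that
brakes \(18\) and \(19\) are zero at its beginning.  Counting time \(t\)
from that moment, we have
\begin{gather}
  \sum_ty_{18}(t)X^t=X^2(1+X+\cdots+X^{k-1})^3\,,\qquad
  y_{19}(t)=y_{18}(t-k)\,.
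  \label{eq:bump}
\end{gather}
Indeed, the accelerations of brake \(18\) have generating function
\((1-X^k)^3/(1-X)\), and passing to \(y_{18}\) multiplies this by
\(X^2/(1-X)^2\).

\begin{proposition}
  \label{prop:faithful}
  For every \(i\) there is a faithful round with blocks \(0,\ldots,i\)
  that satisfies all the above constraints, and every finite faithful
  round ends at rest.  Conversely, in an infinite run every round that
  begins at rest is faithful.
\end{proposition}
\begin{proof}
  In a faithful round the timer sweeps between \(0\) and \(k_0\) and is
  \(0\) after block \(0\).  A brake \(g\leq17\) is zero until the end of
  phase \(g\) of block \(0\).  It then performs complete cycles as in
  Lemma~\ref{lem:load}, and it stays zero after phase \(g\) of the last
  block.  Brakes \(18\) and \(19\) follow~\eqref{eq:bump}.  The
  constraint \(y_g+v_g\geq0\) just says that the next value of \(y_g\)
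  is non-negative.  This proves the first sentence.

  For the converse we use induction on the phases of the round.  The
  timer forces each phase of block \(0\) to have length \(k_0\).
  Consider phase \(g\) of a block \(i\geq1\), and suppose that all
  earlier phases have the correct length.  Then brake \(g\) began its
  current cycle at \((0,0,0)\) and has completed the first two stages of
  Lemma~\ref{lem:load}, with \(r_3=k_i\).  So it is in the state
  \((k_i(k_i+1)/2,-k_i,k_i)\).

  Since \(z_g\) decreases by \(1\) at each step of the phase, the phase
  has length at most \(k_i\).  The run is infinite, so \(y_g\) remains
  non-negative.  By \((*)\) and Lemma~\ref{lem:brake}, the first \(k_i\)
  steps from the beginning of the phase are all made in modes of phase
  \(g\).  The mode that follows the end of a phase \(g\) never has phase
  \(g\).  Hence the length is exactly \(k_i\).
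\end{proof}

\subsection{Controlling Arbitrary Initial States}
\label{sec:monitors}
It remains to force an infinite run to come to rest, and then to perform
arbitrarily long rounds.  Write \([\,\cdot\,]\) for the indicator of a
set of modes, and define the linear form
\[
  \eta:=[\text{working}]+\tau+D\sum_{g=0}^{19}
  \bigl(y_g+(y_g+v_g)+z_g\bigr)\,.
\]
Under our constraints \(\eta\) is a non-negative integer, and it is zero
exactly in idle states at rest.  We complete the loop with six integer
variables:
\begin{align*}
  c_1'&=c_1+1-2\eta\,,&c_2'&=c_2-1+\Lambda\eta\,,\\
  p'&=p+y_{18}-y_{19}-[\mathsf{start}]\,,&c_3'&=c_3+p\,,\\
  \kappa'&=\kappa+[\text{entry mode with \(q\) marked}]
    -[\mathsf{drain}]\,,&K'&=K\,.
\end{align*}
They are subject to \(c_1,c_2,c_3\geq0\) and \(0\leq\kappa\leq K\).  The
positive integer \(\Lambda\) depends only on the machine and is chosen
in the proof of Proposition~\ref{prop:complete}.

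We record how \(p\) behaves in a faithful round.  By~\eqref{eq:bump},
the contribution of \(y_{18}-y_{19}\) to \(p\) during the first \(t\)
steps of block \(j\) is \(\sum_{t-k_j\leq t'<t}y_{18}(t')\), with
\(y_{18}(t')\) read as \(0\) for \(t'<0\).  We call this the \emph{bump}
of the block.  It is non-negative and returns to zero within the block.
The values of \(y_{18}\) over the block sum to \(k_j^3\), so those of
the bump sum to \(k_j^4\).  In particular, the net effect of a finite
faithful round on \(p\) is \(-1\).

\begin{proposition}
  \label{prop:sound}
  If the loop has an infinite run, then only finitely many \(q_i\) are
  marked.
\end{proposition}
\begin{proof}
  Along an infinite run, \(c_1\geq0\) forces \(\eta=0\) infinitely
  often, and \(c_2\geq0\) forces \(\eta>0\) infinitely often.  Idle
  steps preserve rest.  So after a time at which \(\eta=0\), the run
  eventually begins a round at rest.  By
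  Proposition~\ref{prop:faithful} this round is faithful.  It is finite,
  since \(\eta=0\) again later, and so it ends at rest.  Repeating the
  argument, we see that a tail of the run consists of infinitely many
  finite faithful rounds, separated by idle periods at rest.

  Suppose that the number of blocks in these rounds were bounded.  Then
  the bumps would be bounded.  Each round lowers \(p\) by \(1\) and idle
  steps leave it unchanged, so \(p\) would tend to \(-\infty\).  This
  contradicts \(c_3\geq0\).  Hence there are rounds with arbitrarily
  many blocks.

  A round with blocks \(0,\ldots,i\) raises \(\kappa\) by the number of
  marked states among \(q_0,\ldots,q_i\).  This number is therefore at
  most \(K\), which is constant along the run.
\end{proof}

\begin{proposition}
  \label{prop:complete}
  There is a choice of \(\Lambda\), independent of \(k_0\), such that
  the loop has an infinite run whenever only finitely many \(q_i\) are
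  marked.
\end{proposition}
\begin{proof}
  Let \(R_i\) be the faithful round with blocks \(0,\ldots,i\), and let
  \(H_i\) be the sum of \(\eta\) over its steps.  Implied constants
  below depend only on the machine.  Since
  \(5/3\leq k_{j+1}/k_j\leq15\), the round \(R_i\) has \(O(k_i)\) steps.
  The rates are bounded, so \(\eta=O(k_i^2)\) during \(R_i\).  As also
  \(\eta\geq y_{18}\), we get \(k_i^3\leq H_i=O(k_i^3)\).

  Start at rest in mode \(\mathsf{wait}\), with \(c_1=p=\kappa=0\) and
  with \(K\) equal to the number of indices \(i\) for which \(q_i\) is
  marked.  For \(i=0,1,2,\ldots\) in turn, spend \(2H_i\) steps in
  \(\mathsf{wait}\), perform \(R_i\), and stay in \(\mathsf{drain}\)
  until \(\kappa=0\).  Draining takes at least one step, because \(q_0\)
  is marked, and at most \(i+1\leq k_i\) steps.  By the geometric growth
  of the \(k_i\), there is an integer \(\Lambda\), depending only on the
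  machine, such that for every \(i\) at most \(\Lambda k_i^3\) steps
  elapse before the end of \(R_{i+1}\).

  The constraints of Section~\ref{sec:simulation} hold by
  Proposition~\ref{prop:faithful}, and clearly \(0\leq\kappa\leq K\).
  The wait before \(R_i\) adds \(2H_i\) to \(c_1\), and \(R_i\) removes
  at most this amount, so \(c_1\geq0\).  At any time between the end of
  \(R_i\) and the end of \(R_{i+1}\), at most \(i+2\) rounds have begun,
  and therefore
  \[
    c_2\geq c_2(0)+\Lambda H_i-\Lambda k_i^3\geq c_2(0)\,,\qquad
    c_3\geq c_3(0)+k_i^4-(i+2)\Lambda k_i^3\,.
  \]
  Since \(k_i\) grows exponentially, \(k_i^4-(i+2)\Lambda k_i^3\) is
  bounded below.  Only finitely many steps precede the end of \(R_0\).
  So sufficiently large initial values \(c_2(0)\) and \(c_3(0)\) keep
  \(c_2\) and \(c_3\) non-negative forever.
\end{proof}

The loop is computable from \(k_0\), and its number of variables does
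not depend on \(k_0\).  By Propositions~\ref{prop:machine},
\ref{prop:sound}, and~\ref{prop:complete}, its termination is
\(\Pi^0_2\)-hard.  For the matching upper bound, consider any loop in
which every state has finitely many successors.  By K\"onig's lemma it
terminates if and only if for every \(\bx\in\ZZ^d\) there is an \(N\)
such that no run of length \(N\) starts at \(\bx\).  For given \(\bx\)
and \(N\), this is decidable by Theorem~\ref{thm:ILP}.  This completes
the proof of our second main result.

\begin{theorem}
  \label{thm:slc}
  Termination of single-path linear-constraint loops over the integers
  is undecidable.  For finitely branching loops it is
  \(\Pi^0_2\)-complete, and there is a fixed \(d\) such that
  \(\Pi^0_2\)-hardness holds for loops with \(d\) variables in which
  every state has at most two successors.
\end{theorem}

\end{document}
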